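\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Fam}{\mathcal{F}}
\newcommand{\al}{\mathcal{L}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Vb}{\overline{V}}
\newcommand{\Dst}{\mathbb{D}_{\mathrm{st}}}
\newcommand{\Dcris}{\mathbb{D}_{\mathrm{cris}}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Sel}{\mathrm{Sel}}
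\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Hf}{H^1_{\textup{f}}}
\newcommand{\wt}{\widetilde}
\newcommand{\lra}{\longrightarrow}

\numberwithin{equation}{section}
\newtheorem*{thma}{Theorem A}
\newtheorem*{corb}{Corollary B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Non-degeneracy of $p$-adic heights]{On Schneider's conjecture and exceptional zeros for almost all newforms in a congruence class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cyclotomic $p$-adic height pairing is non-degenerate for almost all self-dual newforms which lift a given mod $p$ representation, as the ramification at Taylor--Wiles primes grows. The residual representation is assumed to have large image and no local invariants. The weight and the slope are arbitrary, and the result covers the extended regulator at an exceptional zero. Where Kato's main conjecture is available, this determines the exact order of the exceptional zero. A variant for quadratic twists holds uniformly in the weight.
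\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Fix a prime $p\geq 7$. Schneider \cite{Sch} conjectured that cyclotomic $p$-adic height pairings are non-degenerate. This conjecture separates the known leading term formulae for $p$-adic $L$-functions from the orders of vanishing predicted by Mazur--Tate--Teitelbaum \cite{MTT}. For instance, let $f$ be a newform of even weight $k$ with an exceptional zero at $p$ and with $L(f,k/2)=0$. Benois and B\"uy\"ukboduk \cite{BB} express the second derivative of its $p$-adic $L$-function as a regulator. They deduce that the zero is exactly double under two assumptions: that a Heegner cycle has non-zero Abel--Jacobi image at $p$, and that the height pairing is non-degenerate. The purpose of this article is to prove non-vanishing statements of this kind for almost all newforms in a congruence class.

The non-vanishing of $p$-adic heights is known in few cases. Bertrand \cite{Ber} proved it for CM elliptic curves. Burungale--Disegni \cite{BD} and Disegni \cite{Dis} proved it generically in CM families, and Disegni also treated certain Hida families through an elliptic curve with multiplicative reduction, using \cite{BDGP}. At a good non-ordinary prime one knows in weight two and analytic rank one that at least one of the two natural heights is non-zero \cite{BPS}. We need neither complex multiplication nor a member of the family at which the conclusion is already known, and we use no transcendence theory.

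We now describe the set up. Let $\FF$ be a finite field of characteristic $p$ and let $N$ be prime to $p$. Let $\Vb$ be a two-dimensional $\FF$-representation of $\mathrm{Gal}(\overline{\QQ}/\QQ)$, unramified outside $Np$, whose determinant is the mod $p$ cyclotomic character $\omega$. Write $G_\ell$ for a decomposition group at $\ell$. We assume throughout:
\begin{itemize}
\item[(\textbf{H1})] The image of $\Vb$ contains $\SL_2(\FF_p)$.
\item[(\textbf{H2})] $H^0(G_\ell,\Vb)=0$ for every prime $\ell\mid Np$.
\end{itemize}
We make no assumption on the Selmer group of $\Vb$. A \emph{Taylor--Wiles prime} is a prime $q\nmid N$ with $q\equiv 1 \pmod p$ whose Frobenius has distinct eigenvalues on $\Vb$. For a newform $f$ of even weight $k$ with coefficients in $\overline{\QQ}_p$, let $V_f$ be the self-dual twist of Deligne's representation. For $M\geq 1$, let $Q(M)$ be the set of Taylor--Wiles primes dividing $M$. We let $\Fam_k(M)$ be the set of normalized newforms $f$ of weight $k$, trivial character and level dividing $Np\prod_{q\in Q(M)}q^2$, such that $V_f$ lifts $\Vb$.

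In Proposition~\ref{prop:primes} we construct finitely many Chebotarev sets $\mathcal C_1,\dots,\mathcal C_r$ of Taylor--Wiles primes, independent of $k$. For every $n$, each of them contains a positive density of primes congruent to $1$ modulo $p^n$. Define $\mathrm{depth}(M)$ to be the largest $n$ such that $M$ is divisible by distinct primes $q_i\in\mathcal C_i$ with $q_i\equiv 1\pmod {p^n}$, and to be $0$ if there is no such $n$. We say that a property holds for \emph{almost all} $f\in\Fam_k(M)$ if there is a constant $C$ such that, for every $M$, it fails for at most
\[
C\cdot p^{-\mathrm{depth}(M)}\cdot|\Fam_k(M)|
\]
forms. The depth tends to infinity when $M$ runs through $1!,2!,3!,\dots$, and also when $M$ runs through a set of integers of natural density one.

For $f\in \Fam_k(M)$ the representation $V_f$ is semistable at $p$. To each line $W\subset\Dst(V_f)$ complementary to $\Fil^0\Dst(V_f)$, Nekov\'a\v r \cite{Ne93} attaches a height pairing $h_W$ on the Bloch--Kato Selmer group $\Hf(\QQ,V_f)$. We call such a line a \emph{splitting}. When $f$ is new at $p$, the kernel $D$ of the monodromy operator $\mathbf N$ is a splitting, and we write $\al(f)$ for the Fontaine--Mazur invariant. In this case we also set, for $x\in\Hf(\QQ_p,V_f)$,
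\begin{equation}\label{eqn:logsq}
\log^2(x):=[v,\mathbf Nv],\qquad\text{where }\log x\equiv \mathbf Nv \pmod{\Fil^0}.
\end{equation}
Here $[\,,\,]$ is the alternating pairing on $\Dst(V_f)$. This is a non-zero quadratic form on the line $\Hf(\QQ_p,V_f)$.

\begin{thma}
Fix an even integer $k\geq 2$ and a non-zero polynomial $\Phi\in\overline{\QQ}_p[X,Y]$. Almost all $f\in\Fam_k(M)$ have the following properties.

\textup{i)} Let $S$ consist of $Q(M)$ and the places dividing $Np\infty$. Then $H^2(G_{\QQ,S},V_f)=0$, and $H^1(G_{\QQ,S},V_f)$ is a line which injects into $H^1(\QQ_p,V_f)$. In particular $\dim\Hf(\QQ,V_f)\leq 1$.

\textup{ii)} The pairing $h_W$ is non-degenerate for every $\varphi$-stable splitting $W$.

\textup{iii)} If $f$ is new at $p$, then $\al(f)\neq 0$, and for every non-zero $x\in\Hf(\QQ,V_f)$ we have
\[
\Phi\left(\al(f),\ \frac{h_D(x,x)}{\log^2(\res_p x)}\right)\neq 0 .
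\]
\end{thma}

This is Theorem~\ref{thm:main} below. Part ii) is Schneider's conjecture. Part iii) says that the $\al$-invariant and the normalized height obey no algebraic relation. The vanishing of the extended regulator of \cite{BB} is one such relation, and this gives the following (Corollary~\ref{cor:MTT}).

\begin{corb}
For almost all $f\in\Fam_k(M)$ the following holds. If $a_p(f)=p^{k/2-1}$ and Kato's main conjecture is true for $f$, then the Beilinson--Kato class of $f$ has non-zero restriction at $p$, and
\[
\mathrm{ord}_{s=k/2}\,L_p(f,s)=1+\dim\Hf(\QQ,V_f).
\]
This order is $1$ if $L(f,k/2)\neq 0$ and is $2$ otherwise.
\end{corb}

According to Fouquet--Wan \cite[Theorem 1.1]{FW}, Kato's main conjecture holds throughout $\Fam_k(M)$ under two further conditions. The first is that $(\Vb|_{G_p})^{\mathrm{ss}}$ is not of the form $\psi\oplus\psi$ or $\psi\oplus\psi\omega$. The second is that $\Vb$ is ramified, of non-split Steinberg type, at some $\ell\,\|\,N$. See also \cite{Sk} for weight two.

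The implied constant in Theorem~A depends on $k$. We can remove this dependence at the price of allowing one exception among many quadratic twists. Let $\XX$ be a finite set of Dirichlet characters $\chi$ with $\chi^2=1$ and $\chi(p)=1$, unramified outside $N$, such that each $\Vb\otimes\chi$ satisfies (\textbf{H2}). The sets $\mathcal C_i$ are now allowed to depend on $\XX$.

\begin{thmc}
Almost all $f\in\Fam_k(M)$ have the following properties, with an implied constant that is independent of $k$. Each twist $f\otimes\chi$ with $\chi\in\XX$ satisfies Theorem~A~\textup{i)}. For every splitting $W$, there is at most one $\chi\in\XX$ such that $h_W$ is degenerate on $\Hf(\QQ,V_f\otimes\chi)$.
\end{thmc}

This is Theorem~\ref{thm:uniform}. One can make $\XX$ arbitrarily large by adjoining to $N$ primes whose Frobenius has no eigenvalue $\pm1$ on $\Vb$. So, given $\varepsilon>0$, there are an $\XX$ and a single $M$ for which Schneider's conjecture holds for a proportion at least $1-\varepsilon$ of the pairs $(f,\chi)$, in all weights at once.

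The proof has three steps.
\begin{itemize}
\item We write the height as $\tau-\xi$, where $\tau$ depends only on $V_f|_{G_p}$ and $\xi$ is the ratio of two elements $B$ and $F$ of a global deformation ring. This is a variant of the formulae of Rubin \cite{Ru} and Perrin-Riou \cite{PR}. Results of Kisin show that $\tau$ is algebraic over the local deformation ring (Sections~\ref{sec:selmer} and \ref{sec:heights}).
\item We show that $\xi$ is not constant along the mod $p$ deformations that are trivial at $p$. The leading terms of $F$ and $B$ are Pfaffian expressions in triple cup products, and we prescribe these products by a Chebotarev argument with commutators (Section~\ref{sec:infinitesimal}).
\item Taylor--Wiles--Kisin patching turns this into a count (Section~\ref{sec:patching}).
\end{itemize}
The description of Selmer complexes by skew matrices goes back to Mazur--Rubin \cite{MR} and Nekov\'a\v r \cite{Ne06}. The two isotropic lines of Section~\ref{subsec:local} are those studied in \cite{BKNO}. Our use of auxiliary primes is close in spirit to the governing fields of \cite{Sm} and to the horizontal families of \cite{KN}.

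\begin{rem}
The exceptional forms of sign $-1$ are not a negligible part of the family. If $N$ is the conductor of $\Vb$, they make up the same proportion of $\Fam_k(M)$ as of $\Fam_k(1)$; see Remark~\ref{rem:signs}. This proportion is positive, for example, when $k=2$, $p=7$, $N=13$ and $\Vb$ comes from the curve $y^2+y=x^3+x^2-7x+5$.
\end{rem}

\begin{rem}
We do not prove Schneider's conjecture for any form given in advance. When $L(f,k/2)=0$, we also prove nothing about the complex derivative $L'(f,k/2)$. Corollary~B is therefore the conjecture of \cite{MTT} with the Selmer rank in place of the analytic rank.
\end{rem}

\section{Selmer complexes}\label{sec:selmer}
\subsection{Deformation rings}
We fix $\XX$ as above; for Theorem~A and Corollary~B we take $\XX=\{1\}$. Let $E/\QQ_p$ be a finite extension with integers $\OO$, uniformizer $\varpi$ and residue field $\FF$. We enlarge $E$ so that it contains the coefficients of $\Phi$ and so that $\FF$ contains all eigenvalues occurring on $\Vb$. Let $\ad$ be the trace zero adjoint of $\Vb$. Then $\ad^*\simeq\ad$ and $\ad(1)\simeq\Sym^2\Vb$.

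Let $\Sigma$ be the set of primes dividing $Np$. For a finite set $Q$ of Taylor--Wiles primes, let $\GG_Q$ be the Galois group of the maximal extension of $\QQ$ unramified outside $\Sigma\cup Q\cup\{\infty\}$, and put $\GG=\GG_\emptyset$. For $S\subset\Sigma\cup Q$ and a $\GG_Q$-module $U$, set
\[
\RG(\GG_Q,S;U)=\mathrm{cone}\Bigl(\RG(\GG_Q,U)\lra\bigoplus_{v\in S}\RG(G_v,U)\Bigr)[-1].
\]
If $S\sqcup S'=\Sigma\cup Q$ and $U$ is a finite $\FF$-module, Poitou--Tate duality says that the cup product
\begin{equation}\label{eqn:PT}
H^i(\GG_Q,S;U)\times H^{3-i}(\GG_Q,S';U^*(1))\lra H^3(\GG_Q,\Sigma\cup Q;\FF(1))\xrightarrow{\ \int\ }\FF
\end{equation}
is perfect.

All deformations below have cyclotomic determinant, so they carry an alternating pairing with values in the Tate twist of the coefficients. Let $R_Q$ be the universal deformation ring of $\Vb$ as a $\GG_Q$-module. For $v\in\Sigma$ let $R_v^\square$ be the universal lifting ring of $\Vb|_{G_v}$, and let $R^\loc$ be the completed tensor product of these rings, with maximal ideal $\mm^\loc$. Let $R_Q^\square$ classify deformations together with a framing in the formal group of $\SL_2$ at each $v\in\Sigma$. This is an $R^\loc$-algebra, and
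\[
R_Q^\square\simeq R_Q[[w_1,\dots,w_j]],\qquad j=3|\Sigma|.
\]
The tangent space of $R_Q^\square/\mm^\loc$ is
\[
\mathfrak t_Q:=H^1(\GG_Q,\Sigma;\ad).
\]

Fix a surjection $\lambda:\GG\to\ZZ_p$ which cuts out the cyclotomic $\ZZ_p$-extension. For a representation $T$ over a ring $A$, put $\wt A=A[s]/(s^2)$ and let $\wt T$ be $T\otimes_A\wt A$ twisted by the character $1+s\lambda$.

\subsection{Local cohomology}\label{subsec:local}
Let $T$ be a deformation of $\Vb$ over $A$. We have $H^0(G_v,\Vb)=0$ for all $v\in\Sigma\cup Q$. For $v\in Q$ this is because the Frobenius eigenvalues are distinct and have product $1$. Local duality, the Euler characteristic formula and Nakayama's lemma now give
\begin{equation}\label{eqn:acyclic}
\RG(G_\ell,T)=\RG(G_\ell,\wt T)=0\qquad(\ell\in\Sigma\cup Q,\ \ell\neq p).
\end{equation}
They also show that $\RG(G_p,T)$ and $\RG(G_p,\wt T)$ are concentrated in degree one, where they are free of rank two over $A$ and $\wt A$ and commute with base change. The local duality $\langle\,,\rangle$ on $H^1(G_p,T)$ is perfect and symmetric.

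By \eqref{eqn:acyclic} and Poitou--Tate duality, the image of $H^1(\GG,\Vb)$ in $H^1(G_p,\Vb)$ is an isotropic line. So for the universal lift over $R_p^\square$, Hensel's lemma provides a basis $e,e'$ of $H^1(G_p,T)$ with
\[
\langle e,e\rangle=\langle e',e'\rangle=0,\qquad\langle e,e'\rangle=1 .
\]
We fix lifts $\wt e,\wt e\,'\in H^1(G_p,\wt T)$, and use the same letters for all specializations. Put
\[
\Sel(e)=\{u\in H^1(\GG,\Vb):\res_p u\in\FF e\},
\]
and define $\Sel(e')$ likewise. The lines $\FF e$ and $\FF e'$ are the only isotropic ones, so these two groups differ in dimension by one. We choose the names so that
\begin{equation}\label{eqn:parity}
\dim\Sel(e)\text{ is odd and }\dim\Sel(e')\text{ is even.}
\end{equation}

\subsection{Two determinants}
Let $A=R_Q^\square$ and let $T$ be the universal deformation. By the global Euler characteristic formula, $\RG(\GG_Q,\wt T)$ is represented by a complex $\wt A^{a+1}\to\wt A^a$ in degrees $1$ and $2$. The vector of signed maximal minors of the differential lies in its kernel. It defines a class $\wt z\in H^1(\GG_Q,\wt T)$, which is independent of choices up to $\wt A^\times$.

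\begin{define}\label{def:FB}
Write $\res_p\wt z=\wt F\,\wt e+\wt G\,\wt e\,'$. We define $F,G,B\in R_Q^\square$ by
\[
\wt F\equiv F\pmod s,\qquad \wt G=G+sB .
\]
\end{define}

For a free direct summand $\Lambda\subset H^1(G_p,U)$, let $S^\bullet(U,\Lambda)$ be the Selmer complex defined by the triangle
\[
S^\bullet(U,\Lambda)\lra\RG(\GG_Q,U)\lra \bigl(H^1(G_p,U)/\Lambda\bigr)[-1].
\]
When $U=\wt T$ and $\Lambda$ has rank one, it is represented by the square matrix obtained by adding one row to the differential above. Expanding along that row shows that $\wt G$ is the determinant of $S^\bullet(\wt T,\wt A\,\wt e)$ and that $F$ is the determinant of $S^\bullet(T,Ae')$, up to units.

\begin{lemma}\label{lem:FG}
\textup{i)} We have $FG=0$.

\textup{ii)} For a homogeneous $P\in R^\loc[X,Y]$, the element $F\cdot P(F,B)$ is well defined up to a unit. Up to a unit, it is compatible with the maps $R_Q^\square\to R_{Q'}^\square$ for $Q'\subset Q$.

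\textup{iii)} Let $V$ be the specialization of $T$ at a point, with values in a finite extension $E'$ of $E$, at which $F\neq0$. Then $H^2(\GG_Q,V)=0$, and $\res_p$ maps $H^1(\GG_Q,V)$ isomorphically onto $E'e$. There is a class $\wt y\in H^1(\GG_Q,\wt V)$ with
\[
\res_p\wt y=\wt e+s\,\xi\,\wt e\,',\qquad \xi:=B/F .
\]
\end{lemma}

\begin{proof}
i) Let $z$ be $\wt z$ modulo $s$. The reciprocity law and \eqref{eqn:acyclic} give $0=\langle\res_pz,\res_pz\rangle=2FG$.

ii) Multiplying $\wt z$ by a unit $u_0+su_1$ replaces $(F,B)$ by $(u_0F,u_0B+u_1G)$, so the first claim follows from i). For a deformation unramified at $Q\setminus Q'$, inflation from $\GG_{Q'}$ to $\GG_Q$ is a quasi-isomorphism, because the Frobenius at these primes has no eigenvalue $1$ on $\Vb$. This gives the second claim.

iii) The complex $S^\bullet(V,E'e')$ is acyclic. Hence $H^2(\GG_Q,V)=0$, and $H^1(\GG_Q,V)$ is the line spanned by $z$. By i), $G$ vanishes at our point. Take $\wt y=\wt z/\wt F$.
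\end{proof}

These constructions apply equally to $T\otimes\chi$ for $\chi\in\XX$, and they give elements $F_\chi,B_\chi\in R_Q^\square$. Since $\chi$ is trivial on $G_p$, we use the same pair $\{\wt e,\wt e\,'\}$ for all $\chi$. Only its ordering, which is fixed by \eqref{eqn:parity}, depends on $\chi$.

\section{$p$-adic height pairings}\label{sec:heights}
\subsection{Mixed extensions}
We recall Nekov\'a\v r's construction \cite[\S7]{Ne93}; see also \cite[\S2]{Bes}. Let $V$ be a two-dimensional semistable representation of $G_p$ over a finite extension $E'$ of $E$, with cyclotomic determinant and Hodge--Tate weights $k/2$ and $1-k/2$. We call $V$ \emph{generic} if $\Dcris(V)^{\varphi=1}=0$. The representations $V_f|_{G_p}$ are generic, also when $f$ has an exceptional zero. For generic $V$, the space $\Hf(G_p,V)$ is an isotropic line.

Let $x,y$ be $1$-cocycles with values in $V$. A \emph{mixed extension} $\EE=(y,x,w)$ is given by a $1$-cochain $w$ with values in $E'(1)$ such that $dw=-y\cup x$. It is a four-dimensional representation with graded pieces $E'(1)$, $V$, $E'$ and off-diagonal entries $y$, $x$, $w$.

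Suppose that the classes of $x$ and $y$ lie in $\Hf(G_p,V)$. Then $\EE$ is de Rham, since $tB_{\mathrm{dR}}^+$ has no $G_p$-cohomology, and hence it is semistable. As $V$ is generic and self-dual, there are neither morphisms nor extensions of $(\varphi,\mathbf N)$-modules between $\Dst(V)$ and the other two graded pieces. Thus there is a unique decomposition of $(\varphi,\mathbf N)$-modules
\[
\Dst(\EE)=\Dst(V)\oplus(E'\epsilon_0\oplus E'\epsilon_1),
\]
where $\epsilon_1$ is the standard generator of $\Dst(E'(1))$ and $\epsilon_0$ is a $\varphi$-invariant lift of $1\in\Dst(E')$. For a splitting $W$, the space $\Fil^0\Dst(\EE)$ contains exactly one vector of the form
\begin{equation}\label{eqn:hodgevector}
\epsilon_0+v+b\,\epsilon_1,\qquad v\in W,\quad b\in E'.
\end{equation}
Up to sign, $v$ is $\log x$. The local height $h_{p,W}(\EE)$ is the fixed multiple of $b$ for which
\begin{equation}\label{eqn:normalization}
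h_{p,W}(y,x,w+\kappa)=h_{p,W}(y,x,w)+\inv_p(\lambda\cup\kappa),\qquad\kappa\in Z^1(G_p,E'(1)).
\end{equation}

Now let $V$ be a representation of $\GG_Q$ which lifts $\Vb$ and is generic at $p$, and let $x,y\in\Hf(\QQ,V)$. All local invariants of $y\cup x$ vanish, so there is a mixed extension $\EE$ over $\GG_Q$. For $\ell\neq p$, by \eqref{eqn:acyclic}, the restriction $\EE|_{G_\ell}$ is isomorphic to a mixed extension $(0,0,w_\ell)$. Up to a non-zero normalizing constant, Nekov\'a\v r's height is
\[
h_W(x,y)=h_{p,W}(\EE|_{G_p})+\sum_{\ell\neq p}\inv_\ell(\lambda\cup w_\ell).
\]

\subsection{A Rubin-style formula}
A cocycle with values in $\wt V$ has the form $\wt y=y+sy'$, where $dy=0$ and $dy'=-\lambda\cup y$. If $(y,x,w)$ is a mixed extension, then
\[
\mu(\wt y,x,w):=\lambda\cup w+y'\cup x
\]
is a $2$-cocycle with values in $E'(1)$. Indeed, its coboundary is $\lambda\cup y\cup x-\lambda\cup y\cup x$.

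We record how $\mu$ depends on the cocycles. Let $b,b'\in V$. The substitution
\[
(x,w)\longmapsto(x+db,\ w+y\cup b)
\]
changes $\mu$ by $-d(y'\cup b)$, and the substitution
\[
(y,y',w)\longmapsto(y+db,\ y'+db'+\lambda\cup b,\ w-b\cup x)
\]
changes $\mu$ by $d(b'\cup x)$. Neither changes the isomorphism class of the mixed extension. Together with \eqref{eqn:normalization}, this shows that for local cocycles at $p$ the quantity
\[
\eta_W(\wt y,x):=h_{p,W}(y,x,w)-\inv_p\,\mu(\wt y,x,w)
\]
is independent of $w$ and depends only on the classes of $\wt y$ and $x$.

\begin{define}
Let $V$ be a generic lift of $\Vb|_{G_p}$ such that $e$ spans $\Hf(G_p,V)$. For a splitting $W$ we set $\tau_W(V):=\eta_W(\wt e,e)$.
\end{define}

\begin{prop}\label{prop:rubin}
In the situation of Lemma~\ref{lem:FG}~\textup{iii)}, suppose that $V$ is generic at $p$. If $e$ does not span $\Hf(G_p,V)$, then $\Hf(\QQ,V)=0$. If it does, then $\Hf(\QQ,V)$ is spanned by a class $y$ with $\res_py=e$, and
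\[
h_W(y,y)=\tau_W(V|_{G_p})-\xi .
\]
\end{prop}

\begin{proof}
Only the formula needs proof. Take $\wt y$ as in Lemma~\ref{lem:FG} and a global mixed extension $(y,y,w)$. At $\ell\neq p$ we can make both cocycles vanish by the substitutions above, so $\inv_\ell\,\mu(\wt y,y,w)=\inv_\ell(\lambda\cup w_\ell)$. The invariants of $\mu$ sum to zero. Therefore
\[
h_W(y,y)=\eta_W(\wt e+s\xi\wt e\,',e)=\eta_W(\wt e,e)-\xi\langle e',e\rangle.\qedhere
\]
\end{proof}

\subsection{Variation over semistable deformation rings}
We use the following results of Kisin \cite[Theorems 2.5.5, 2.7.6, 3.3.4 and \S2.6]{Ki08}.
\begin{itemize}
\item[(K1)] There is a reduced $\OO$-flat quotient $R_p^k$ of $R_p^\square$ whose $\overline{\QQ}_p$-points are the semistable lifts with Hodge--Tate weights $k/2$ and $1-k/2$. If it is non-zero, it is equidimensional of dimension $5$. On a dense open subset, $\Spec R_p^k[1/p]$ is regular and its complete local rings classify semistable lifts.
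\item[(K2)] Let $U$ be a representation of $G_p$ over a complete local noetherian $\OO$-flat domain $A$ with finite residue field. The locus in $\Spec A[1/p]$ where $U$ is semistable, with weights in a given interval, is Zariski closed. If it is everything, then over a dense Zariski open subset there is a filtered $(\varphi,\mathbf N)$-module, functorial in $U$, which specializes to $\Dst$ at every point with values in a finite $E$-algebra.
\end{itemize}

Let $\mathfrak x$ be a $\overline{\QQ}_p$-point of $R_p^k$ whose representation $V_{\mathfrak x}$ is generic, and let $\xi\in\overline{\QQ}_p$. We call the pair $(\mathfrak x,\xi)$ \emph{bad} if one of the following holds:
\begin{itemize}
\item[a)] $V_{\mathfrak x}$ is not crystalline and $\al(V_{\mathfrak x})=0$;
\item[b)] $e$ spans $\Hf(G_p,V_{\mathfrak x})$, and $\xi=\tau_W(V_{\mathfrak x})$ for some $\varphi$-stable splitting $W$;
\item[c)] $e$ spans $\Hf(G_p,V_{\mathfrak x})$, the representation $V_{\mathfrak x}$ is not crystalline, and
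\[
\Phi\bigl(\al(V_{\mathfrak x}),\ (\tau_D(V_{\mathfrak x})-\xi)/\log^2(e)\bigr)=0 .
\]
\end{itemize}

\begin{prop}\label{prop:P}
There is a homogeneous polynomial $P\in R_p^k[X,Y]$, non-zero modulo every minimal prime of $R_p^k/\varpi$, such that $P_{\mathfrak x}(1,\xi)=0$ for every bad pair $(\mathfrak x,\xi)$.
\end{prop}

\begin{proof}
Let $A$ be the quotient of $R_p^k$ by a minimal prime. We first show that the bad pairs are not Zariski dense in $\mathbb P^1_A$. In doing so we may replace $\Spec A$ by any dense open subset $\mathcal U$.

By (K2) we may assume that $\mathbf N$ is either zero on $\mathcal U$ or nowhere zero on $\mathcal U$. In the first case a) and c) do not occur. In the second case $\al$ is a regular function on $\mathcal U$. At a regular point, replacing $\al$ by $\al+\epsilon$ in the filtered module defines a semistable lift over the dual numbers. By (K1) this is a tangent vector, and $d\al$ does not vanish on it. Hence $\al$ is transcendental over $E$. This disposes of a).

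For b) and c) we may assume that the generic $V_{\mathfrak x}$ for which $e$ spans $\Hf$ are Zariski dense in $\Spec A$. Choose cocycles over $A$ representing $\wt e$ and $e$. Since $\langle e,e\rangle=0$ in $A$, there is a mixed extension $\EE=(e,e,w)$ over $A$, and $\inv_p\,\mu(\wt e,e,w)$ is an element of $A$. The representation $\EE$ is semistable at a dense set of points, so (K2) applies to it. Genericity is then an open condition, and we may assume that it holds on $\mathcal U$.

The $\varphi$-stable splittings form a scheme $\mathcal U'$ of finite type over $\mathcal U$. It is quasi-finite, because weak admissibility prevents $\varphi$ from being scalar. The vector \eqref{eqn:hodgevector} is obtained from the filtered module by linear algebra. So $\tau_W$ is a regular function on $\mathcal U'$. The pairs b) lie in the image of its graph, which is not dense in $\mathcal U\times\mathbb A^1$.

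In the same way, when $\mathbf N\neq0$, the functions $\tau_D$ and $\log^2(e)^{\pm1}$ are regular on $\mathcal U$. As $\al$ is transcendental, the expression in c) is a non-zero polynomial in $\xi$ over $\mathrm{Frac}(A)$. So the pairs c) are not dense either.

Let $Z$ be the Zariski closure of the bad pairs in $\mathbb P^1_{R_p^k}$, a scheme of dimension $6$. We have shown that $\dim Z\leq 5$. No component of $Z$ lies in the special fibre, so $\dim (Z\otimes\FF)\leq 4$. If $\qq$ is a minimal prime of $R_p^k/\varpi$, the projective line over $R_p^k/\qq$ has dimension $5$ and is therefore not contained in $Z$. Graded prime avoidance now gives $P$ in the ideal of $Z$.
\end{proof}

We fix a homogeneous lift of $P$ to $R_p^\square[X,Y]$ and denote it by the same letter.

\section{Infinitesimal deformations of Selmer complexes}\label{sec:infinitesimal}
\subsection{Triple products}
For $\chi\in\XX$ put $\Vb_\chi=\Vb\otimes\chi$. Let $U_\chi^{\pm}$ be the module $\Vb_\chi\otimes\wt\FF$ twisted by $1\pm s\lambda$. The pairing on $\Vb$ puts $U_\chi^+$ and $U_\chi^-$ in duality, with values in $\wt\FF(1)$.

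Let $(U,U')$ be either $(\Vb_\chi,\Vb_\chi)$ or $(U_\chi^+,U_\chi^-)$. By \eqref{eqn:acyclic} we have $H^1(\GG,U)=H^1(\GG_Q,Q;U)$, and similarly for $U'$. For $c\in\mathfrak t_Q$, $u\in H^1(\GG,U)$ and $v\in H^1(\GG,U')$ we may therefore define
\[
\langle c,u,v\rangle=\int c\cup u\cup v ,
\]
which lies in $\FF$ or in $\wt\FF$ respectively.

The class $c$ defines a deformation $U_c$ of $U$ over $\FF[\epsilon]$, trivialized on $G_p$. A free summand $\Lambda\subset H^1(G_p,U)$ therefore gives a deformation $S^\bullet(U_c,\Lambda[\epsilon])$ of $S^\bullet(U,\Lambda)$, with a connecting map
\[
\partial_c:H^1(S^\bullet(U,\Lambda))\lra H^2(S^\bullet(U,\Lambda))\simeq H^1(S^\bullet(U',\Lambda^\perp))^* .
\]

\begin{lemma}\label{lem:connecting}
Up to a universal sign, $\partial_c(u)(v)=\langle c,u,v\rangle$.
\end{lemma}

\begin{proof}
After conjugation we may assume that the cocycle $c$ vanishes on $G_p$ and that the trivialization is the identity. Lift $\Lambda$ to a module of cocycles. Then $S^\bullet(U_c,\Lambda[\epsilon])$ is the shifted cone of
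\[
C^\bullet(\GG_Q,U_c)\oplus\Lambda[\epsilon][-1]\lra C^\bullet(G_p,U)[\epsilon].
\]
Its differential differs from the constant one only by $\epsilon\,c\,\cup$ on global cochains. So $\partial_c(u)$ is the image of the class $c\cup u$ in $H^2(\GG_Q,\{p\};U)=H^2(\GG_Q,\Sigma\cup Q;U)$. On this image, the duality of Selmer complexes is given by \eqref{eqn:PT}.
\end{proof}

\subsection{The choice of primes}
Let $\KK\subset\GG$ be the subgroup which acts trivially on $\Vb$, on $\mu_{p^\infty}$ and on all $\chi\in\XX$. Let $\mathfrak S$ be the commutator subgroup of $\GG/\KK$. By (\textbf{H1}) and Dickson's classification, $\mathfrak S$ acts on $\Vb$ faithfully, as a conjugate of $\SL_2(\FF')$ for some finite field $\FF'$. It contains $-1$, and $H^1(\mathfrak S,\ad)=0$ by \cite[Lemma 2.48]{DDT}. Hence restriction to $\KK$ is injective on $H^1(\GG,\Vb_\chi)$ and on $H^1(\GG,\ad(1))$.

Consider classes
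\[
u\in H^1(\GG,\Vb_\chi),\qquad \wt u=u+su'\in H^1(\GG,U_\chi^+),\qquad \wt v=v+sv'\in H^1(\GG,U_\chi^-).
\]
On $\KK$, the cochains $u,u',v,v'$ are $\mathfrak S$-equivariant homomorphisms $\KK\to\Vb$. Let $\HH_\chi$ be the finite-dimensional space spanned by all homomorphisms which arise in this way. Under the action $(\sigma a)(h)=\sigma\cdot a(\sigma^{-1}h\sigma)$ of $\sigma\in\GG$, we have
\begin{equation}\label{eqn:action}
\sigma u=\chi(\sigma)u,\qquad\sigma u'=\chi(\sigma)(u'-\lambda(\sigma)u),\qquad\sigma v'=\chi(\sigma)(v'+\lambda(\sigma)v).
\end{equation}
So the $\HH_\chi$ lie in distinct generalized eigenspaces, and their sum $\HH$ is direct.

\begin{prop}\label{prop:primes}
There are a finite Galois extension $L/\QQ$ and elements $g_1,\dots,g_r\in\GG$ acting trivially on $\mu_{p^\infty}$ with the following property. Let $\mathcal C_i$ be the set of primes $q\nmid Np$ whose Frobenius in $\mathrm{Gal}(L/\QQ)$ is conjugate to $g_i$. Then $\mathcal C_i$ consists of Taylor--Wiles primes, and for every set $Q=\{q_1,\dots,q_r\}$ of distinct primes $q_i\in\mathcal C_i$ we have:

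\textup{i)} $\dim\mathfrak t_Q=r-1$.

\textup{ii)} There is a linear map $\theta\mapsto c_\theta$ from the space of alternating forms on $\HH$ to $\mathfrak t_Q$ such that, for all $\chi\in\XX$,
\begin{align*}
\langle c_\theta,u,v\rangle&=\theta(u,v)&&\bigl(u,v\in H^1(\GG,\Vb_\chi)\bigr),\\
\langle c_\theta,\wt u,\wt v\rangle&=\theta(u,v)+s\bigl(\theta(u',v)+\theta(u,v')\bigr)&&\bigl(\wt u\in H^1(\GG,U^+_\chi),\ \wt v\in H^1(\GG,U^-_\chi)\bigr).
\end{align*}
\end{prop}

We call such a set $Q$ \emph{basic}. We say that it has \emph{level $n$} if all its elements are congruent to $1$ modulo $p^n$. Since $g_i$ fixes $\mu_{p^\infty}$, the primes of $\mathcal C_i$ with this congruence have positive density.

\begin{proof}
Call $g\in\GG$ \emph{regular} if it fixes $\mu_{p^\infty}$ and has distinct eigenvalues on $\Vb$. Such elements exist in the preimage of $\mathfrak S$. For regular $g$, let $\pi_g$ be the projection of $\ad(1)$ onto the line $\ad(1)/(g-1)$. We shall construct a non-empty finite list of regular elements.

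\emph{Step 1.} Let $\eta\in H^1(\GG,\ad(1))$ be non-zero. Its values on $\KK$ span the irreducible module $\ad(1)$. For $h\in\KK$ we have $\eta(hg)=\eta(h)+\eta(g)$ and $\pi_{hg}=\pi_g$. So there is a regular $g$ with $\pi_g\eta(g)\neq0$. We put one such $g$ in our list for each $\eta$.

\emph{Step 2.} Set
\[
\Gamma=\bigoplus_{\chi\in\XX}\Bigl(H^1(\GG,\Vb_\chi)^{\otimes2}\ \oplus\ H^1(\GG,U_\chi^+)\otimes_\FF H^1(\GG,U_\chi^-)\Bigr).
\]
Define the \emph{symbol} $\Gamma\to\wedge^2\HH$ by $u\otimes v\mapsto u\wedge v$ and $\wt u\otimes\wt v\mapsto u'\wedge v+u\wedge v'$. Multiplication gives a pairing $\Vb_\chi\times\Vb_\chi\to\Sym^2\Vb=\ad(1)$. The coefficient of $s$ in the product gives a pairing $U_\chi^+\times U_\chi^-\to\ad(1)$. We denote both by a dot.

Let $\gamma\in\Gamma$ have non-zero symbol. Write $\gamma=\sum_i a_i\otimes b_i$ with cocycles $a_i,b_i$, and write $\gamma$ also for the cocycle $\sum_i a_i\cup b_i\in Z^2(\GG,\ad(1))$. We claim that
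\begin{equation}\label{eqn:span}
\text{the elements }\gamma(h,h')-\gamma(h',h),\text{ for }h,h'\in\KK,\text{ span }\ad(1).
\end{equation}
Indeed, $\Vb$ is absolutely irreducible under $\mathfrak S$, so the image of the evaluation map $\KK\to\HH^*\otimes\Vb$ spans its target. The expression in \eqref{eqn:span} is the pull-back of a bilinear map on $\HH^*\otimes\Vb$. That map sends $(\phi\otimes x,\phi'\otimes x)$ to $x^2$ times the value of the symbol at $(\phi,\phi')$. The squares $x^2$ span $\Sym^2\Vb$, and the claim follows.

There are finitely many cochains $\eta\in C^1(\GG,\ad(1))$ with $d\eta=\gamma$, possibly none. For such an $\eta$ and a regular $g$, put
\[
\Psi_\eta(g)=\pi_g\Bigl(\eta(g)-\sum_i\bigl((g-1)^{-1}a_i(g)\bigr)\cdot b_i(g)\Bigr).
\]
Let $h,h'\in\KK$ and $\kappa=hh'h^{-1}h'^{-1}$. All $a_i$ and $b_i$ vanish at $\kappa$, so $\eta(\kappa\sigma)=\eta(\kappa)+\eta(\sigma)$ for every $\sigma\in\GG$. Taking $\sigma=h'h$ and then $\sigma=g$, we find
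\[
\eta(\kappa)=\gamma(h',h)-\gamma(h,h'),\qquad\Psi_\eta(\kappa g)=\Psi_\eta(g)+\pi_g\eta(\kappa).
\]
By \eqref{eqn:span} there is therefore a regular $g$ with $\Psi_\eta(g)\neq0$. We add one such $g$ to our list for each of the finitely many pairs $(\gamma,\eta)$. Finally we choose $L$, unramified outside $Np$, so that all the modules and cochains above factor through $\mathrm{Gal}(L/\QQ)$.

\emph{Step 3.} Let $Q$ be as in the statement. A class in $H^1(\GG_Q,\ad(1))$ which is trivial at every $q\in Q$ comes from $\GG$, and so it is zero by Step 1. Hence $H^1(\GG_Q,Q;\ad(1))=\bigoplus_{q\in Q}H^0(G_q,\ad(1))$ has dimension $r$. By \eqref{eqn:PT}, the complex $\RG(\GG_Q,\Sigma;\ad)$ has $h^2=r$ and $h^3=0$. It also has $h^0=0$, and its Euler characteristic is $-2+3=1$. This proves i).

For ii), consider the cup product map $\Gamma\to H^2(\GG_Q,Q;\ad(1))=\mathfrak t_Q^*$. We claim that the symbol vanishes on its kernel. Suppose that $\gamma=\sum a_i\otimes b_i$ lies in the kernel and has non-zero symbol. Write $a_i|_{G_q}=d\alpha_{i,q}$; thus $\alpha_{i,q}=(\mathrm{Fr}_q-1)^{-1}a_i(\mathrm{Fr}_q)$. There is then $\eta\in C^1(\GG_Q,\ad(1))$ with $d\eta=\gamma$ such that
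\[
\eta|_{G_q}-\sum_i\alpha_{i,q}\cup b_i\quad\text{is a coboundary for every }q\in Q .
\]
In particular $\eta$ vanishes on the inertia groups at $Q$. On the kernel of $\GG_Q\to\GG$ it is an equivariant homomorphism, so it vanishes there and factors through $\GG$. Evaluating at Frobenius, we get $\Psi_\eta(g)=0$ for every $g$ in our list. This contradicts Step 2, and the claim follows.

The symbol thus factors through a subspace of $\mathfrak t_Q^*$. Extend it linearly to a map $\mathfrak t_Q^*\to\wedge^2\HH$. The transpose of this map is the required $\theta\mapsto c_\theta$.
\end{proof}

\subsection{Leading terms}
Let $h$ be the maximum of $\dim H^1(\GG,\Vb_\chi)$ over $\chi\in\XX$, and put
\[
A_0=\FF[[x_1,\dots,x_{r-1}]]/\mm^{2h+1},\qquad\mm=(x_1,\dots,x_{r-1}).
\]

\begin{thm}\label{thm:leading}
Let $Q$ be basic, and suppose that there is a surjection $R_Q^\square/\mm^\loc\to A_0$. Then the following hold in $A_0$.

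\textup{i)} For each $\chi\in\XX$, the elements $F_\chi$ and $B_\chi$ are linearly independent over $\FF$.

\textup{ii)} For $\chi\neq\chi'$ in $\XX$, we have $B_\chi F_{\chi'}\neq B_{\chi'}F_\chi$.
\end{thm}

\begin{proof}
The tangent space of $A_0$ is $\mathfrak t_Q$. So the initial form of a non-zero $a\in A_0$ is a homogeneous polynomial on $\mathfrak t_Q$. Let $\mathrm{in}(a)$ be its pull-back under $\theta\mapsto c_\theta$. We shall prove:
\begin{itemize}
\item[$(*)$] Let $a$ be $F_\chi$ or $B_\chi-tF_\chi$ with $t\in\FF$. Then $a$ has order at most $h$, and $\mathrm{in}(a)$ is a non-zero polynomial which involves only $\theta|_{\HH_\chi}$.
\end{itemize}
We drop $\chi$ from the notation. Let $T$ be the deformation over $A_0$. Its restriction to $G_p$ is constant.

A minimal model of $S^\bullet(T,A_0e')$ is a square matrix with entries in $\mm$, of size $\dim\Sel(e')$. By Lemma~\ref{lem:connecting} and Proposition~\ref{prop:primes}, its linear part at $c_\theta$ is $\pm\theta|_{\Sel(e')}$. The generic alternating form of even size has non-zero determinant. This proves $(*)$ for $F$. Since $FG=0$, it also shows that $G\in\mm^{h+1}$.

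Replacing $\wt e$ by $\wt e+st\,\wt e\,'$ replaces $B$ by $B-tF$. The argument below applies to any lift $\wt e$, so it suffices to treat $B$. Let $n=\dim\Sel(e)$, which is odd. A minimal model of $S^\bullet(\wt T,\wt A_0\,\wt e)$ is an $n\times n$ matrix $\mathsf M+s\mathsf H$, where $\mathsf M$ has entries in $\mm$ and $\mathsf H$ has entries in $A_0$. By duality we regard the Taylor coefficients of $\mathsf M$ and $\mathsf H$ as bilinear forms on $\Sel(e)$. The determinant of $\mathsf M+s\mathsf H$ is a unit times $G+sB$. Comparing coefficients of $s$ gives
\begin{equation}\label{eqn:B}
B\equiv(\text{unit})\cdot\mathrm{tr}\bigl(\mathrm{adj}(\mathsf M)\,\mathsf H\bigr)\pmod{\mm^{h+1}} .
\end{equation}
The linear part of $\mathsf M$ at $c_\theta$ is $\pm\theta|_{\Sel(e)}$. Hence $\mathrm{adj}(\mathsf M)$ has order at least $n-1$, and its part of degree $n-1$ at $c_\theta$ is $\pi(\theta)\otimes\pi(\theta)$, up to a non-zero constant. Here $\pi(\theta)\in\Sel(e)$ is the vector of signed sub-Pfaffians. Whenever the radical of $\theta|_{\Sel(e)}$ is a line, $\pi(\theta)$ spans it.

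The constant term $\mathsf H(0)$ is the connecting map attached to $0\to\Vb\to U^+\to\Vb\to0$. We claim that it is symmetric. If $u\in\Sel(e)$ and $\res_pu=0$, then $u$ comes from $H^1(\GG_Q,\Sigma\cup Q;\Vb)$. Up to a common sign, $\mathsf H(0)(u,v)$ and $\mathsf H(0)(v,u)$ are then $\int\lambda\cup u\cup v$ and $\int\lambda\cup v\cup u$. These agree, because $u$ and $v$ have odd degree and the pairing on $\Vb$ is alternating. Such $u$ form a subspace of codimension at most one, which proves the claim. There are now two cases.

\emph{Case 1: $\mathsf H(0)\neq0$.} The part of degree $n-1$ of \eqref{eqn:B} pulls back to a non-zero multiple of $\mathsf H(0)(\pi(\theta),\pi(\theta))$. By symmetry there is $u$ with $\mathsf H(0)(u,u)\neq0$. The polynomial does not vanish at any $\theta$ whose radical on $\Sel(e)$ is $\FF u$.

\emph{Case 2: $\mathsf H(0)=0$.} The cohomology of $S^\bullet(U^+,\wt\FF\,\wt e)$ is then free over $\wt\FF$ in degrees $1$ and $2$. The bases of the minimal model give linear sections
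\[
u\longmapsto u+su'\in H^1(\GG,U^+),\qquad u\longmapsto u+su''\in H^1(\GG,U^-)
\]
on $\Sel(e)$, into the Selmer group and the dual Selmer group respectively. Apply Lemma~\ref{lem:connecting} to $U^+$ and use Proposition~\ref{prop:primes}. We find that the linear part of $\mathsf H$ at $c_\theta$ is
\[
(u,v)\longmapsto\pm\bigl(\theta(u',v)+\theta(u,v'')\bigr).
\]
So $B$ has order at least $n$, and its part of degree $n$ pulls back to a non-zero multiple of
\[
\theta(u'-u'',u),\qquad u=\pi(\theta).
\]
Fix $u\neq0$ in $\Sel(e)$. By \eqref{eqn:action} we have $\sigma(u'-u'')=\chi(\sigma)\bigl(u'-u''-2\lambda(\sigma)u\bigr)$. As $\lambda$ is non-zero modulo $p$, the element $u'-u''$ of $\HH_\chi$ does not lie in $\Sel(e)$. We can therefore choose $\theta$ with radical $\FF u$ on $\Sel(e)$ and with $\theta(u'-u'',u)\neq0$.

This proves $(*)$, and i) follows. For ii), suppose that $B_\chi F_{\chi'}=B_{\chi'}F_\chi$. Then for every $t\in\FF$,
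\[
\mathrm{in}(B_\chi-tF_\chi)\,\mathrm{in}(F_{\chi'})=\mathrm{in}(B_{\chi'}-tF_{\chi'})\,\mathrm{in}(F_\chi),
\]
since the corresponding products in $A_0$ have order at most $2h$. The variables attached to $\chi$ and to $\chi'$ are disjoint. Hence $\mathrm{in}(B_\chi-tF_\chi)=\kappa_t\,\mathrm{in}(F_\chi)$ with $\kappa_t\in\FF^\times$. In particular each $B_\chi-tF_\chi$ has the same order as $F_\chi$, so $\kappa_t=\kappa_0-t$. Taking $t=\kappa_0$ gives a contradiction.
\end{proof}

\section{Patching}\label{sec:patching}
\subsection{Modules of modular forms}
For a Taylor--Wiles prime $q$, let $\Delta_q$ be the maximal $p$-quotient of $(\ZZ/q)^\times$, and choose an eigenvalue $\alpha_q$ of Frobenius on $\Vb$. Put $\Delta_Q=\prod_{q\in Q}\Delta_q$. Every deformation of $\Vb|_{G_q}$ is a sum of two characters, and the one attached to $\alpha_q$ makes $R_Q$ an $\OO[\Delta_Q]$-algebra.

Let $K_Q\subset\mathrm{PGL}_2(\widehat\ZZ)$ consist of the matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ such that $c$ is divisible by $Np\prod_{q\in Q} q$ and $a/d$ is trivial in $\Delta_Q$. Let $\sigma_k=\Sym^{k-2}\OO^2\otimes\det^{1-k/2}$, viewed as a representation of the Iwahori subgroup at $p$. For a subquotient $\sigma$ of some $\sigma_k$, let $\MM_Q(\sigma)$ be the first homology of the modular curve of level $K_Q$ with coefficients in $\sigma$, localized at the Hecke ideal defined by $\Vb$ and by the conditions $U_q\equiv\alpha_q$.

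As $\Vb$ is absolutely irreducible, the localized homology vanishes in all other degrees. We have the following standard facts \cite{TW,DDT,Dia}.
\begin{itemize}
\item[(M1)] The functor $\MM_Q$ is exact and takes values in $R_Q$-modules. If $\sigma$ is free over $\OO$ (resp.\ $\FF$), then $\MM_Q(\sigma)$ is free over $\OO[\Delta_Q]$ (resp.\ $\FF[\Delta_Q]$), of a rank $d(\sigma)$ which is independent of $Q$.
\item[(M2)] For $Q'\subset Q$ we have $\MM_Q(\sigma)\otimes_{\OO[\Delta_Q]}\OO[\Delta_{Q'}]\simeq\MM_{Q'}(\sigma)$ as $R_Q$-modules.
\item[(M3)] For $Q=Q(M)$, the $R_Q$-module $\MM_Q(\sigma_k)\otimes\overline{\QQ}_p$ is the direct sum of the characters attached to the forms $f\in\Fam_k(M)$. Each occurs with a multiplicity between $1$ and a constant $m_0$ depending only on $Np$.
\end{itemize}
In particular
\begin{equation}\label{eqn:total}
|\Fam_k(M)|\geq d(\sigma_k)\,|\Delta_{Q(M)}|/m_0 .
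\end{equation}

\begin{rem}\label{rem:signs}
Fact (M1) also holds with hyperspecial level at $p$, and for a lattice stable under the normalizer of the Iwahori subgroup. It therefore holds on each Atkin--Lehner eigenspace at $N$ and $p$. The local root numbers at $Q$ are $+1$, since $\Delta_Q$ has odd order. If $N$ is the conductor of $\Vb$, it follows that the number of $p$-old forms in $\Fam_k(M)$ is $|\Delta_{Q(M)}|$ times the number in $\Fam_k(1)$. The same is true of the number of $p$-new forms with given $a_p$ and given root number.
\end{rem}

Put $\MM_Q^\square(\sigma)=\MM_Q(\sigma)\otimes_{R_Q}R_Q^\square$. By local-global compatibility, $R^\loc$ acts on $\MM_Q^\square(\sigma_k)$ through the completed tensor product $R^\loc_k$ of $R_p^k$ with the maximal reduced $\OO$-flat quotients of the $R_\ell^\square$, $\ell\mid N$. The latter have dimension $4$ by \cite[Theorem 2.1.6]{Gee}. Hence
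\begin{equation}\label{eqn:dim}
\dim R_k^\loc/\varpi=j+1 .
\end{equation}

\subsection{A bound for the degenerate locus}
Let $\Theta\in R_Q^\square$ be one of the two elements
\[
\Theta_{\mathrm A}=F\cdot P(F,B)\quad(\text{when }\XX=\{1\}),\qquad
\Theta_{\mathrm C}=\prod_{\chi\in\XX}F_\chi\prod_{\chi\neq\chi'}(B_\chi F_{\chi'}-B_{\chi'}F_\chi).
\]
By Lemma~\ref{lem:FG} and its proof, both are well defined and compatible with shrinking $Q$, up to units. Note that $\Theta_{\mathrm C}$ does not depend on $k$.

Let $S_\infty=\FF[[y_1,\dots,y_r,w_1,\dots,w_j]]$, with maximal ideal $\mathfrak n$. Let $\mathfrak b_n$ be the ideal generated by the $p^n$-th powers of the variables. For basic $Q$ we let $1+y_i$ act as a generator of $\Delta_{q_i}$. If $Q$ has level $n$, then $\MM_Q^\square(\sigma)/(\varpi,\mathfrak b_n)$ is free of rank $d(\sigma)$ over $S_\infty/\mathfrak b_n$. Set
\[
l_{Q,n}(\sigma)=\dim_\FF\MM_Q^\square(\sigma)/(\varpi,\mathfrak b_n,\Theta).
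\]

\begin{prop}\label{prop:patch}
There is a constant $C_k$ such that $l_{Q,n}(\sigma_k)\leq C_k\,p^{n(r+j-1)}$ for every $n$ and every basic $Q$ of level $n$.
\end{prop}

\begin{proof}
We may assume that $d=d(\sigma_k)>0$. Let $\delta_{Q,n}\in S_\infty/\mathfrak b_n$ be the determinant of $\Theta$ acting on $\MM_Q^\square(\sigma_k)/(\varpi,\mathfrak b_n)$. We claim that there is $n_0$ such that $\delta_{Q,n}\notin\mathfrak n^{n_0}$ whenever $n\geq n_0$.

The claim suffices. The cokernel of $\Theta$ has $d$ generators and is killed by $\delta_{Q,n}$. After extending scalars and making a linear change of variables, which preserves $\mathfrak b_n$, a lift of $\delta_{Q,n}$ becomes distinguished of degree less than $n_0$ in one variable. So $l_{Q,n}(\sigma_k)\leq dn_0\,p^{n(r+j-1)}$. The finitely many $n<n_0$ are absorbed in the constant.

Suppose that the claim is false. Then for each $i$ there is a basic $Q_i$, of level at least $i$, such that $\Theta$ has determinant zero on $\mathcal N_i=\MM_{Q_i}^\square(\sigma_k)/(\varpi,\mathfrak n^i)$. Put
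\[
R_\infty=(R^\loc/\varpi)[[x_1,\dots,x_{r-1}]].
\]
By Proposition~\ref{prop:primes}~i) there are $R^\loc$-algebra surjections $\phi_i:R_\infty\to R_{Q_i}^\square/\varpi$. For each $i$ choose lifts to $R_\infty$ of the variables of $S_\infty$ and of all $F_\chi$ and $B_\chi$. We now patch as in \cite{TW,Dia,Ki09}. After passing to a subsequence, these lifts converge, and there is an $R_\infty$-module $\mathcal N_\infty$ with the following two properties:
\begin{itemize}
\item it is free of rank $d$ over $S_\infty$, which acts through $R_\infty$;
\item for each $a$ we have $\mathcal N_\infty/\mathfrak n^a\simeq\mathcal N_i/\mathfrak n^a$ for all large $i$, compatibly with both actions.
\end{itemize}
Write $F_\chi,B_\chi,\Theta\in R_\infty$ for the limits. Then $\Theta$ has determinant zero on $\mathcal N_\infty$, so it lies in an associated prime of $\mathcal N_\infty$.

The module $\mathcal N_\infty$ has depth $r+j$ over $(R_k^\loc/\varpi)[[x_1,\dots,x_{r-1}]]$, and by \eqref{eqn:dim} this ring has dimension $r+j$. So each associated prime is generated by a minimal prime $\qq$ of $R_k^\loc/\varpi$. In particular $\mathrm{Ann}(\mathcal N_\infty)\subset\mm^\loc R_\infty$.

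The ideals $\mathrm{Ann}(\mathcal N_\infty/\mathfrak n^a)$ decrease to $\mathrm{Ann}(\mathcal N_\infty)$, and each contains $\ker\phi_i$ for large $i$. By compactness, the natural map $R_\infty\to A_0$ therefore factors through $\phi_i$ for large $i$. Thus Theorem~\ref{thm:leading} applies to $Q_i$, and its conclusions pass to the limit. They hold a fortiori in the domain $R_\infty/\mm^\loc=\FF[[x_1,\dots,x_{r-1}]]$.

It follows at once that $\Theta_{\mathrm C}\notin\mm^\loc R_\infty$. So $\Theta_{\mathrm C}$ lies in no associated prime, which is a contradiction.

Now consider $\Theta_{\mathrm A}$, and suppose that it lies in the prime generated by $\qq$. Let $\mathcal D=R_k^\loc/\qq$, with fraction field $K$. Then $F\cdot P(F,B)=0$ in the domain $\mathcal D[[x_1,\dots,x_{r-1}]]$, in which $F\neq0$. The ring $R_k^\loc/\varpi$ is flat over $R_p^k/\varpi$, so $\qq$ lies over a minimal prime of the latter. By Proposition~\ref{prop:P}, the polynomial $P$ is non-zero over $\mathcal D$. Hence $B/F$ is algebraic over $K$. But $K$ is algebraically closed in the fraction field of $K[[x_1,\dots,x_{r-1}]]$, so $B/F\in K$. This means that all $2\times2$ minors formed from the Taylor coefficients of $F$ and $B$ vanish in $\mathcal D$. Reducing modulo $\mm^\loc$, we find that $F$ and $B$ are linearly dependent over $\FF$. This contradicts Theorem~\ref{thm:leading}~i).
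\end{proof}

Let $Q=Q(M)$. A form $f\in\Fam_k(M)$ defines a map $R_Q^\square\to\OO_f[[w_1,\dots,w_j]]$, where $\OO_f$ is the ring of integers of a finite extension of $E$. Let $\mathcal B_k(M)$ be the set of $f$ for which this map kills $\Theta$.

\begin{lemma}\label{lem:count}
If $Q=Q(M)$ contains a basic set $Q'$ of level $n$, then
\[
|\mathcal B_k(M)|\leq|\Delta_Q|\;p^{-n(r+j)}\;l_{Q',n}(\sigma_k).
\]
\end{lemma}

\begin{proof}
Let $\MM'$ be the largest $\OO$-torsion-free quotient of $\MM_Q(\sigma_k)$ supported on $\mathcal B_k(M)$. By (M3) its rank is at least $|\mathcal B_k(M)|$, and $\Theta$ kills $\MM'[[w_1,\dots,w_j]]$. Let $\Delta'$ be the kernel of $\Delta_Q\to\Delta_{Q'}/p^n$, which has order $|\Delta_Q|p^{-nr}$. By Nakayama's lemma, the $\Delta'$-coinvariants of $\MM'/\varpi$ have dimension at least $|\mathcal B_k(M)|/|\Delta'|$. By (M2), the tensor product of these coinvariants with $\FF[w_1,\dots,w_j]/(w_1^{p^n},\dots,w_j^{p^n})$ is a quotient of $\MM_{Q'}^\square(\sigma_k)/(\varpi,\mathfrak b_n,\Theta)$. Comparing dimensions gives the lemma.
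\end{proof}

\section{Main results}
\subsection{Non-degeneracy of $p$-adic heights}

\begin{thm}\label{thm:main}
There is a constant $C=C(\Vb,N,k,\Phi)$ such that, for every $M$, properties \textup{i)}, \textup{ii)} and \textup{iii)} of Theorem~A hold for all but at most $C\,p^{-\mathrm{depth}(M)}\,|\Fam_k(M)|$ forms $f\in\Fam_k(M)$.
\end{thm}

\begin{proof}
We may assume that $n=\mathrm{depth}(M)\geq1$ and that $d(\sigma_k)>0$. Take $\Theta=\Theta_{\mathrm A}$. Lemma~\ref{lem:count}, Proposition~\ref{prop:patch} and \eqref{eqn:total} give
\[
|\mathcal B_k(M)|\leq C_k\,p^{-n}\,|\Delta_{Q(M)}|\leq m_0C_k\,p^{-n}\,|\Fam_k(M)| .
\]
Let $f\notin\mathcal B_k(M)$. We can choose framings of $V_f$ at which $F\cdot P(F,B)\neq0$. Let $\mathfrak x$ be the resulting point of $R_p^k$ and put $\xi=B/F$. Property i) is Lemma~\ref{lem:FG}~iii). Since $P_{\mathfrak x}(1,\xi)\neq0$, the pair $(\mathfrak x,\xi)$ is not bad. In particular $\al(f)\neq0$ if $f$ is new at $p$.

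If $\Hf(\QQ,V_f)=0$ there is nothing more to prove. Otherwise Proposition~\ref{prop:rubin} gives a generator $y$ with $\res_py=e$ and $h_W(y,y)=\tau_W-\xi$. The failure of conditions b) and c) is then exactly ii) and the rest of iii).
\end{proof}

\subsection{Exceptional zeros}
Suppose that $a_p(f)=p^{k/2-1}$. We write $L_p(f,s)$ for the $p$-adic $L$-function denoted by $L_{p,\alpha}(f,\omega^{k/2},s)$ in \cite{BB}, and $z_f^{\mathrm{BK}}\in H^1(\GG_Q,V_f)$ for the Beilinson--Kato class.

We recall what we need from \cite{BB}. The extended Selmer group of $V_f$ is the direct sum of $\Hf(\QQ,V_f)$ and a line with a generator $\partial$ (written $\partial_0(d_{\wt\delta})$ there). It carries a symmetric height pairing $\mathfrak h_p$. For $x\in\Hf(\QQ,V_f)$ put
\[
\mathrm{Reg}(x)=\mathfrak h_p(\partial,\partial)\,\mathfrak h_p(x,x)-\mathfrak h_p(\partial,x)^2 .
\]
If $L(f,k/2)=0$, then $L_p(f,s)$ vanishes to order at least two at $k/2$, and $\mathrm{Reg}(z_f^{\mathrm{BK}})$ is a multiple of $L_p''(f,k/2)$ by \cite[Theorem A]{BB}.

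\begin{lemma}\label{lem:reg}
There is $c_0\in\QQ_p$, depending only on $p$ and $k$, such that $\mathrm{Reg}(x)$ is a non-zero multiple of $\al(f)\,h_D(x,x)-c_0\log^2(\res_px)$.
\end{lemma}

\begin{proof}
By \cite[Theorem IV]{Ben} and the comparison with Nekov\'a\v r's pairing given there, $\mathfrak h_p(x,x)$ is a fixed non-zero multiple of $h_D(x,x)$.

Let $\mathbb D\simeq\mathcal R(|x|x^{k/2})$ be the $(\varphi,\Gamma)$-submodule attached to $D$. The class $\partial$ comes from a generator of $\Dst(V_f)/D$, which we lift to $v\in\Dst(V_f)$. By \cite[Theorem 4.10]{BB} we have, up to fixed signs,
\[
\mathfrak h_p(\partial,\partial)=\al(f)\,a,\qquad\mathfrak h_p(\partial,x)=b .
\]
Here $a\neq0$ is the coordinate of the local class of $\partial$ in the line $H^1(\mathbb D)/\Hf(\mathbb D)$, and $b$ is the coordinate of $\res_px$ in the line $\Hf(\mathbb D)$. Both coordinates are normalized by pairing with $v$. The monodromy operator and the Bloch--Kato logarithm give other coordinates on the same two lines, and $\mathbb D$ depends only on $p$ and $k$. Hence $a$ and $b$ are fixed multiples of $[v,\mathbf Nv]$ and $[v,\log x]$, where $\log x$ is taken in $D$. By \eqref{eqn:logsq}, $b^2/a$ is a fixed multiple of $\log^2(\res_px)$.
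\end{proof}

\begin{cor}\label{cor:MTT}
Let $f\in\Fam_k(M)$ have the properties of Theorem~A for $\Phi=XY-c_0$. Suppose that $a_p(f)=p^{k/2-1}$ and that Kato's main conjecture \cite[Conjecture 12.10]{Ka} holds for $f$. Then $\res_pz_f^{\mathrm{BK}}\neq0$, and one of the following holds:
\begin{itemize}
\item $L(f,k/2)\neq0$, $\Hf(\QQ,V_f)=0$ and $\mathrm{ord}_{s=k/2}L_p(f,s)=1$;
\item $L(f,k/2)=0$, $\dim\Hf(\QQ,V_f)=1$ and $\mathrm{ord}_{s=k/2}L_p(f,s)=2$.
\end{itemize}
\end{cor}

\begin{proof}
Localize the Iwasawa cohomology of $V_f$ at the augmentation ideal. By \eqref{eqn:acyclic} the primes $\ell\neq p$ do not affect the result. Since $H^2(\GG_Q,V_f)=0$, the localized $H^2$ vanishes, and the localized $H^1$ is free of rank one with reduction $H^1(\GG_Q,V_f)$. The main conjecture then says that Kato's element generates it. So $z_f^{\mathrm{BK}}\neq0$, and $\res_pz_f^{\mathrm{BK}}\neq0$ by property i).

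By Kato's explicit reciprocity law, $L(f,k/2)=0$ if and only if $z_f^{\mathrm{BK}}\in\Hf(\QQ,V_f)$. This in turn holds if and only if $\Hf(\QQ,V_f)\neq0$.

If $L(f,k/2)\neq0$, then $L_p'(f,k/2)$ is a non-zero multiple of $\al(f)$ by the theorem of Kato--Kurihara--Tsuji and Stevens \cite[Th\'eor\`eme 4.17]{Col}, and $\al(f)\neq0$ by property iii). If $L(f,k/2)=0$, then $\mathrm{Reg}(z_f^{\mathrm{BK}})\neq0$ by property iii) and Lemma~\ref{lem:reg}. Hence $L_p''(f,k/2)\neq0$.
\end{proof}

\subsection{Uniformity in the weight}

\begin{thm}\label{thm:uniform}
There is a constant $C=C(\Vb,N,\XX)$ such that, for every $M$ and every even $k\geq2$, the conclusions of Theorem~C hold for all but at most $C\,p^{-\mathrm{depth}(M)}\,|\Fam_k(M)|$ forms $f\in\Fam_k(M)$.
\end{thm}

\begin{proof}
Take $\Theta=\Theta_{\mathrm C}$. We may assume that $n=\mathrm{depth}(M)\geq1$, and we let $Q'\subset Q(M)$ be basic of level $n$. We use d\'evissage in the coefficients, as in \cite{Ki09}.

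The Jordan--H\"older factors of $\sigma_k/\varpi$ under the Iwahori subgroup are the characters $\psi=(a/d)^i$. Each of them is a quotient of $\sigma_{k'}/\varpi$ for some even $k'\leq2p-2$. Let $C'$ be the largest of the constants $C_{k'}$ of Proposition~\ref{prop:patch} for these weights. By (M1), $l_{Q',n}(\psi)\leq C'p^{n(r+j-1)}$, and $l_{Q',n}(\psi)=0$ if $d(\psi)=0$. Moreover $d$ is additive and $l_{Q',n}$ is subadditive in exact sequences. Hence
\[
l_{Q',n}(\sigma_k)\leq C'\,d(\sigma_k)\,p^{n(r+j-1)} .
\]
By Lemma~\ref{lem:count} and \eqref{eqn:total}, we obtain $|\mathcal B_k(M)|\leq m_0C'p^{-n}|\Fam_k(M)|$.

Let $f\notin\mathcal B_k(M)$, and choose framings of $V_f$ at which $\Theta_{\mathrm C}\neq0$. Then every $F_\chi$ is non-zero, so every twist has property i) by Lemma~\ref{lem:FG}. Also, the numbers $\xi_\chi=B_\chi/F_\chi$ are pairwise distinct.

Consider the $\chi$ for which $\Hf(\QQ,V_f\otimes\chi)\neq0$. By Proposition~\ref{prop:rubin}, each of them orders the pair $\{\wt e,\wt e\,'\}$ so that $e$ spans $\Hf(G_p,V_f)$. They therefore share the same local term $\tau_W$, and the height of the generator is $\tau_W-\xi_\chi$. This vanishes for at most one $\chi$.
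\end{proof}

\end{document}
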